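\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\def\PP{{\mathbb P}}
\def\cA{{\mathcal A}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\ev{\varepsilon}
\def\End{{\rm End}}
\def\PGL{{\rm PGL}}
\def\Pic{{\rm Pic}}
\def\Sym{{\rm Sym}}

\title{Interpolation for Veronese Varieties and Generic Hyperplane Arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^{N-1}$ be the $d$th Veronese embedding of $\PP^n$,
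where $N=\binom{n+d}{n}$, over an algebraically closed field whose
characteristic does not divide $d$.

We prove that, for all $n\geq 1$ and $d\geq 2$, some projective
transform of $X$ passes through $N+n+1$ general points, the largest
number allowed by a count of parameters. This answers a question of
Landesman and Patel. The proof uses the vertices of two generic
hyperplane arrangements. We also determine which collections of general
linear subspaces can be met by a Veronese variety, and we bound from
below the number of Veronese varieties through $N+n+1$ general points.
This number is $1$ only for $n=1$.
\end{abstract}

\maketitle

\section{Introduction}

The interpolation problem asks how many general points of a projective
space can be placed on a variety of a prescribed type. Its prototype is
the classical theorem that $d+3$ general points of $\PP^d$ lie on exactly
one rational normal curve (see, e.g., \cite[Theorem 1.18]{Harris}).
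Larson and Vogt \cite{LV} solved the problem for Brill--Noether curves.
In higher dimension, Landesman \cite{Landesman} treated varieties of
minimal degree, and Landesman and Patel \cite{LP} del Pezzo surfaces.

Fix $n\geq 1$ and $d\geq 2$, and put $N=\binom{n+d}{n}$.
By a {\it Veronese variety} we mean the image of $\PP^n$ in $\PP^{N-1}$
under a basis of the forms of degree $d$. These varieties have codimension
$N-n-1$, and they form a family of dimension
$$
N^2-(n+1)^2=(N+n+1)(N-n-1).
$$
One therefore expects a finite, nonzero number $\nu(n,d)$ of them to pass
through $N+n+1$ general points. For $n\geq 2$, in characteristic zero, the
following cases are known:
\begin{itemize}
\item
$\nu(2,2)=4$ (Coble \cite{Coble}).
\item
$\nu(2,3)>0$ (Landesman--Patel \cite{LP}), and in fact $\nu(2,3)=4246$
(Deopurkar--Patel \cite{DP}).
\item
$\nu(n,2)\geq 2^{n(n-1)}$ if $n$ is odd (Shang \cite{Shang}).
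\end{itemize}
Landesman and Patel \cite{LP} asked whether the expectation is correct for
all $n$ and $d$. To our knowledge, no further case has been settled.

We answer this question affirmatively, in characteristic zero and in every
characteristic not dividing $d$. Moreover, we show that $\nu(n,d)\geq d$
for all $n\geq 2$, with a bound that grows rapidly with $n$. We also extend
Shang's bound to even $n$ and, for each $n\geq 3$, to infinitely many $d$.

The method comes from the proof of Holm's conjecture by Nakashima, Okuyama,
and Saito \cite{NOS}. To study operators of order $m$, they add hyperplanes
to a generic arrangement until its vertices and the complementary products
of linear forms give dual bases in degree $m$. We use such dual bases in
degrees $d$ and $d+1$. They yield $N+n+1$ points of $\PP^n$ which lie on no
hypersurface of degree $d$, and yet impose dependent conditions in degree
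$d+1$. At such points the infinitesimal interpolation problem reduces to
Euler's identity.

In \S 2 we translate the problem into one on the normal bundle, and in \S 3
we give a criterion for a set of points to solve it
(Theorem \ref{thm:criterion}). In \S 4 we recall the dual bases of
\cite{NOS} and construct points satisfying the criterion.
The question of Landesman and Patel is answered in \S 5
(Theorem \ref{thm:main}), and points are replaced by linear subspaces in
\S 6 (Theorem \ref{thm:linear}).

The last two sections concern the number $\nu(n,d)$. In \S 7 we obtain a
lower bound for all $n\geq 2$ by moving points along lines of the
arrangement (Theorem \ref{thm:lines}). In \S 8 we generalize the bound of
\cite{Shang} (Theorem \ref{thm:curves}).

\section{The Normal Bundle of a Veronese Variety}

We work over an algebraically closed field $K$, with $n\geq 1$ and
$d\geq 2$. Let $V=K^{n+1}$, let $S=K[x_0,\ldots,x_n]=\bigoplus_m S_m$ be the
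ring of polynomial functions on $V$, and let
$\partial_l=\partial/\partial x_l$. Set
$$
N:=\binom{n+d}{n},\qquad s:=N+n+1,\qquad c:=N-n-1>0.
$$

Let $E:=S_d^*$, and let $\PP(E)=\PP^{N-1}$ be the space of lines in $E$.
For $z\in V$, let $\ev(z)\in E$ be the evaluation at $z$. The map
$[z]\mapsto[\ev(z)]$ embeds $\PP^n$ in $\PP(E)$; we call its image $X$.
For $z\neq 0$, let $T_z\subset E$ be the cone over the embedded tangent
space of $X$ at $[\ev(z)]$. Then $\dim E/T_z=c$, and
\begin{equation}
\label{eqn:conormal}
(E/T_z)^*=\{G\in S_d\mid
G(z)=\partial_0G(z)=\cdots=\partial_nG(z)=0\}.
\end{equation}

Let $\cN$ be the normal bundle of $X$. Since
$H^1(\cO_X)=H^1(T_X)=0$, the maps
$$
\End(E)=H^0(E\otimes\cO_{\PP^n}(d))\to H^0(T_{\PP(E)}|_X)\to H^0(\cN)
$$
are surjective. Their kernels have dimensions $1$ and $(n+1)^2-1$. Hence
\begin{equation}
\label{eqn:h0}
\dim H^0(\cN)=N^2-(n+1)^2=sc.
\end{equation}

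For a tuple $Z=(z_1,\ldots,z_q)$ of nonzero vectors of $V$, let
$[Z]\in X^q$ be the tuple of the points $[\ev(z_i)]$, and define
$$
\rho_Z:\End(E)\ni A\mapsto (A\ev(z_i) \bmod T_{z_i})_i
\in\bigoplus_{i=1}^qE/T_{z_i}.
$$
We identify $E/T_{z_i}$ with the fiber of $\cN$ at $[\ev(z_i)]$.
Then $\rho_Z$ is the surjection $\End(E)\to H^0(\cN)$ followed by the
evaluation at $[Z]$. Its surjectivity is an open condition on $Z$.
We shall also need the space of relations
$$
R(Z):=\Big\{(r_1,\ldots,r_q)\in K^q \Bigm| \sum_i r_i\ev(z_i)=0\Big\}.
$$

The Veronese varieties are the transforms of $X$ under $\Gamma:=\PGL(E)$.
The reduced stabilizer $\Gamma_X$ of $X$ maps bijectively onto the
automorphism group of $\PP^n$, so $\dim\Gamma/\Gamma_X=sc$. Put
$$
\cI_q:=\Gamma\times^{\Gamma_X}X^q.
$$
This is a smooth irreducible variety of dimension $sc+qn$. Its points are
the pairs $(X',\xi)$ of a Veronese variety $X'$ and a tuple
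$\xi\in (X')^q$. Let
$$
\pi_q:\cI_q\ni(X',\xi)\mapsto\xi\in\PP(E)^q.
$$
This morphism is $\Gamma$-equivariant. For $q=s$, its source and target
both have dimension $s(N-1)$.

The next two lemmas are standard (for the first, cf.\
\cite[Appendix A]{LP}).

\begin{lemma}
\label{lem:differential}
The image of the differential of $\pi_q$ at $(X,[Z])$ contains the tangent
space of $X^q$, and its quotient by that space is the image of $\rho_Z$.
In particular, $\pi_s$ is \'etale at $(X,[Z])$ if and only if $\rho_Z$ is
surjective.
\end{lemma}

\begin{proof}
The map $\Gamma\times X^q\to\cI_q$ is smooth, and its composite with
$\pi_q$ is $(\gamma,\xi)\mapsto\gamma\xi$. Differentiate this composite at
$(1,[Z])$.
\end{proof}

\begin{lemma}
\label{lem:etale}
Let $f:Y\to Y'$ be a morphism between smooth irreducible varieties of the
same dimension, and let $k\geq 1$. The points of $Y'$ having at least $k$
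preimages at which $f$ is \'etale form an open set. If this set is nonempty
and $U\subset Y$ is open and dense, then a general point of $Y'$ has at
least $k$ preimages in $U$.
\end{lemma}

\begin{proof}
Remove the diagonals from the $k$-fold fiber power, over $Y'$, of the
\'etale locus of $f$. What remains is \'etale over $Y'$, and its image is
the set in question. The second assertion holds because $f(Y\setminus U)$
is not dense.
\end{proof}

\section{A Cayley--Bacharach criterion}

{\bf From now on, except in Remark \ref{rem:char2}, the characteristic of
$K$ does not divide $d$.}

\begin{lemma}
\label{lem:Euler}
Let $F_0,\ldots,F_n\in S_d$. If $\sum_jx_j\partial_lF_j=0$ for
$l=0,\ldots,n$, then $F_0=\cdots=F_n=0$.
\end{lemma}

\begin{proof}
Put $\Phi:=\sum_jx_jF_j\in S_{d+1}$. The hypothesis says that
$\partial_l\Phi=F_l$ for all $l$. By Euler's identity,
$$
(d+1)\Phi=\sum_lx_l\partial_l\Phi=\sum_lx_lF_l=\Phi.
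$$
As $d\neq0$ in $K$, we get $\Phi=0$, and so $F_l=\partial_l\Phi=0$.
\end{proof}

\begin{theorem}
\label{thm:criterion}
Let $Z=(z_1,\ldots,z_s)$ be a tuple of nonzero vectors of $V$ with the
following two properties:
\begin{enumerate}
\item[{\rm (1)}]
No nonzero element of $S_d$ vanishes at all the $z_i$.
\item[{\rm (2)}]
There exist $\lambda_1,\ldots,\lambda_s\in K^\times$ such that
$\sum_i\lambda_iG(z_i)=0$ for all $G\in S_{d+1}$.
\end{enumerate}
Then $\rho_Z$ is surjective.
\end{theorem}

\begin{proof}
By (1), the $\ev(z_i)$ span $E$, so $\dim R(Z)=s-N=n+1$.
Applying (2) to the products $xF$ with $x\in S_1$ and $F\in S_d$, we obtain
a linear map
\begin{equation}
\label{eqn:relations}
S_1\ni x\mapsto(\lambda_ix(z_i))_i\in R(Z).
\end{equation}
If $x$ is in its kernel, then $x^d$ vanishes at all the $z_i$, and $x=0$ by
(1). Hence \eqref{eqn:relations} is an isomorphism.

Consider a linear form on $\bigoplus_iE/T_{z_i}$ which vanishes on the image
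of $\rho_Z$. By \eqref{eqn:conormal}, it is a tuple $(G_1,\ldots,G_s)$ of
elements of $S_d$, and $\partial_lG_i(z_i)=0$ for all $i$ and $l$.
For $F\in S_d$ and $\eta\in E$, let $A\in\End(E)$ send $\zeta$ to
$\zeta(F)\eta$. The value of our linear form at $\rho_Z(A)$ is
$\eta(\sum_iF(z_i)G_i)$. Since such $A$ span $\End(E)$, vanishing on the
image of $\rho_Z$ is equivalent to
\begin{equation}
\label{eqn:cokernel}
\sum_iF(z_i)G_i=0\qquad\text{for all $F\in S_d$},
\end{equation}
that is, to $(G_i)_i\in R(Z)\otimes S_d$. By \eqref{eqn:relations}, there
exist $F_0,\ldots,F_n\in S_d$ such that
$$
G_i=\lambda_i\sum_{j=0}^nx_j(z_i)F_j\qquad(i=1,\ldots,s).
$$
Therefore
$$
0=\partial_lG_i(z_i)=\lambda_i\Big(\sum_jx_j\partial_lF_j\Big)(z_i)
$$
for all $i$ and $l$. The form $\sum_jx_j\partial_lF_j$ has degree $d$, so it
is zero by (1). Lemma \ref{lem:Euler} shows that all $F_j$, and hence all
$G_i$, are zero.
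\end{proof}

\begin{remark}
The isomorphism \eqref{eqn:relations} says that the $s$ points
$[z_i]\in\PP^n$ are the Gale transform, or associated set, of their own
Veronese images. Association was applied to this interpolation problem in
\cite{Coble} and \cite{LP}. For its connection with Cayley--Bacharach
relations, see \cite{EP}.
\end{remark}

\section{Generic arrangements}

An arrangement $\cA$ of hyperplanes through the origin of $V$, with defining
linear forms $p_H$ $(H\in\cA)$, is called {\it generic} when any $n+1$ of
the $p_H$ are linearly independent. We write $\cA^{(k)}$ for the set of
$k$-element subsets of $\cA$, and likewise for other finite sets.
For $\cH\in\cA^{(n)}$, choose a nonzero vector $z_\cH$ on the line
$\bigcap_{H\in\cH}H$, and call it a {\it vertex} of $\cA$.

\begin{lemma}[Lemma 4.2 in \cite{NOS}; cf.\ \cite{CY}]
\label{lem:dual}
Let $\cA$ be generic with $n+m$ hyperplanes, where $m\geq 1$. For
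$\cH\in\cA^{(n)}$, put $P_\cH:=\prod_{H\in\cA\setminus\cH}p_H$.
Then $P_\cH(z_{\cH'})\neq0$ if and only if $\cH=\cH'$.
The $P_\cH$ form a basis of $S_m$, and no nonzero element of $S_m$ vanishes
at all the vertices.
\end{lemma}

\begin{proof}
By genericity, $p_H(z_{\cH'})=0$ exactly when $H\in\cH'$. This gives the
first assertion. The others follow, because
$\sharp\cA^{(n)}=\binom{n+m}{n}=\dim S_m$.
\end{proof}

We apply this to hyperplanes osculating a rational normal curve; such
arrangements are familiar from the theory of Schwarzenberger bundles
\cite{DK}. Identify $V$ with the space of polynomials in $t$ of degree at
most $n$. For $f\in V$ and $a\in K$, put $p_a(f):=f(a)$, and let
$p_\infty(f)$ be the coefficient of $t^n$ in $f$. Any $n+1$ of the forms
$p_a$ $(a\in K\cup\{\infty\})$ are linearly independent.

Set $r:=n+d$ and $[r]:=\{1,\ldots,r\}$. Take pairwise distinct elements
$$
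a_1,\ldots,a_r,\ b_0,\ldots,b_n\in K.
$$
For $T\subset[r]$ and $0\leq j\leq n$, put
\begin{gather*}
z_T:=\prod_{i\in T}(t-a_i),\qquad
P_T:=\prod_{i\in[r]\setminus T}p_{a_i},\\
\alpha:=\prod_{i=1}^r(t-a_i),\qquad
\beta:=\prod_{j=0}^n(t-b_j),\qquad
y_j:=\frac{\beta}{t-b_j}.
\end{gather*}
The $N$ vectors $z_I$ $(I\in[r]^{(n)})$ are the vertices of the arrangement
defined by $p_{a_1},\ldots,p_{a_r}$. The $n+1$ vectors $y_j$ are the
vertices of the one defined by $p_{b_0},\ldots,p_{b_n}$. Define nonzero
constants
\begin{equation}
\label{eqn:weights}
\lambda_I:=\prod_{i\in[r]\setminus I}\frac{-\beta(a_i)}{z_I(a_i)},
\qquad
\mu_j:=\frac{\alpha(b_j)}{\beta'(b_j)}.
\end{equation}

\begin{proposition}
\label{prop:identity}
For every $G\in S_{d+1}$,
\begin{equation}
\label{eqn:identity}
\sum_{j=0}^n\mu_jG(y_j)=\sum_{I\in[r]^{(n)}}\lambda_IG(z_I).
\end{equation}
\end{proposition}

\begin{proof}
Add the hyperplane $p_\infty=0$ to the first arrangement. The result is
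generic with $n+d+1$ hyperplanes. By Lemma \ref{lem:dual}, the forms
$$
p_\infty P_I\quad(I\in[r]^{(n)}),\qquad P_J\quad(J\in[r]^{(n-1)})
$$
constitute a basis of $S_{d+1}$. We check \eqref{eqn:identity} on this
basis.

Let $T\subset[r]$ with $\sharp T\leq n$, and put
$\kappa_T:=\prod_{i\notin T}(-\beta(a_i))$. From
$p_{a_i}(y_j)=-\beta(a_i)/(b_j-a_i)$ we get
$P_T(y_j)=\kappa_Tz_T(b_j)/\alpha(b_j)$. Lagrange's formula
$f=\sum_jf(b_j)y_j/\beta'(b_j)$, valid for $f\in V$, then gives
\begin{equation}
\label{eqn:Lagrange}
\sum_j\mu_jP_T(y_j)=\kappa_T\sum_j\frac{z_T(b_j)}{\beta'(b_j)}
=\kappa_T\,p_\infty(z_T).
\end{equation}

Let $G=P_J$. The left hand side of \eqref{eqn:identity} is zero by
\eqref{eqn:Lagrange}, since $\deg z_J=n-1$. The right hand side is zero,
since every $I$ contains an index outside $J$.

Let $G=p_\infty P_I$. The form $p_\infty$ takes the value $1$ at all the
vertices of both arrangements. Hence the left hand side is $\kappa_I$ by
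\eqref{eqn:Lagrange}, and the right hand side is
$\lambda_IP_I(z_I)=\kappa_I$ by Lemma \ref{lem:dual}.
\end{proof}

\begin{corollary}
\label{cor:Z0}
Let $Z_0$ be the tuple consisting of the $z_I$ $(I\in[r]^{(n)})$ and
$y_0,\ldots,y_n$. Then $\rho_{Z_0}$ is surjective.
\end{corollary}

\begin{proof}
The tuple has length $s$. It satisfies (1) of Theorem \ref{thm:criterion} by
Lemma \ref{lem:dual}, and (2) by Proposition \ref{prop:identity}.
\end{proof}

\begin{example}
Let $n=d=2$. Then $Z_0$ consists of the six vertices of a complete
quadrilateral and the three vertices of a triangle, all seven sides being
tangent to one conic. By \eqref{eqn:identity}, these nine points lie on a
pencil of cubics.
\end{example}

\section{The case of points}

We can now answer the question of Landesman and Patel.

\begin{theorem}
\label{thm:main}
Let $n\geq1$ and $d\geq2$, and suppose that the characteristic of $K$ does
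not divide $d$. Let $s=\binom{n+d}{n}+n+1$.
\begin{enumerate}
\item[{\rm (1)}]
For general $\xi_1,\ldots,\xi_s\in X$, the evaluation map
$H^0(\cN)\to\bigoplus_i\cN|_{\xi_i}$ is an isomorphism.
\item[{\rm (2)}]
The number $\nu(n,d)$ of Veronese varieties through $s$ general points of
$\PP^{N-1}$ is finite and nonzero.
\item[{\rm (3)}]
No Veronese variety passes through $s+1$ general points of $\PP^{N-1}$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Corollary \ref{cor:Z0}, $\rho_Z$ is surjective for general $Z$ of length
$s$. Together with \eqref{eqn:h0}, this gives (1).

By Lemma \ref{lem:differential}, $\pi_s$ is \'etale at $(X,[Z_0])$. As
$\cI_s$ is irreducible, $\pi_s$ is dominant and generically finite. This is
(2).

Finally, $\dim\cI_{s+1}=(s+1)(N-1)-c$, so $\pi_{s+1}$ is not dominant.
\end{proof}

\begin{remark}
\label{rem:char2}
Assertion (1) needs some hypothesis on the characteristic. Suppose that
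$K$ has characteristic $2$, $d=2$, and $n\geq2$. For any $Z$ of length $s$,
consider the tuples $(G_i)_i$ in $R(Z)\otimes\sum_jKx_j^2$. They form a
space of dimension at least $(n+1)^2$, they satisfy \eqref{eqn:cokernel},
and all $\partial_lG_i$ are zero. Since $\sum_iG_i(z_i)=0$, the equations
$G_i(z_i)=0$ impose at most $s-1<(n+1)^2$ conditions on them. Hence $\rho_Z$
is never surjective. For $n=2$ this failure was observed by Landesman
\cite{Landesman}. We do not know whether (2) always holds when the
characteristic divides $d$.
\end{remark}

\section{The case of linear subspaces}

Meeting a linear subspace of dimension $c-e$ is expected to impose $e$
conditions on a Veronese variety. The next theorem says that Veronese
varieties satisfy strong interpolation in the sense of \cite{LP}.
A general passage from points to linear subspaces is found in
\cite[Theorem A.7]{LP}; we include a short proof for our case.

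\begin{theorem}
\label{thm:linear}
Let $0\leq e_1,\ldots,e_q\leq c$, and let
$\Lambda_1,\ldots,\Lambda_q\subset\PP^{N-1}$ be general linear subspaces
with $\dim\Lambda_i=c-e_i$. Then some Veronese variety meets all the
$\Lambda_i$ if and only if
$$
e_1+\cdots+e_q\leq N^2-(n+1)^2.
$$
\end{theorem}

\begin{proof}
Let $B$ be the product of Grassmannians parametrizing $(\Lambda_i)_i$, and
let $\cJ\subset\cI_q\times B$ be defined by $\xi_i\in\Lambda_i$ for all $i$.
It is a bundle over $\cI_q$ whose fibers are products of Grassmannians.
Thus $\cJ$ is irreducible, and, as $\Lambda_i$ has codimension $n+e_i$,
$$
\dim\cJ-\dim B=sc-\sum_ie_i.
$$
So the inequality is necessary.

Suppose that $\sum_ie_i\leq sc$, and take $Z=(z_1,\ldots,z_q)$ general.
By Theorem \ref{thm:main} (1), the transpose of $\rho_Z$ embeds each
$(E/T_{z_i})^*$ as a subspace $W_i$ of $\End(E)^*$, and any $k$ of the $W_i$
span a space of dimension $c\min\{k,s\}$. This is at least the sum of the
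corresponding $e_i$.

Rado's theorem \cite{Rado} states that a finite family of subspaces admits
linearly independent representatives if, for all $k$, any $k$ of its members
span a space of dimension at least $k$. Apply it to the family in which
$W_i$ occurs $e_i$ times. We obtain subspaces
$T_{z_i}\subset T'_i\subset E$ with $\dim E/T'_i=e_i$, for which the map
$\End(E)\to\bigoplus_iE/T'_i$ induced by $\rho_Z$ is surjective.

Write $T'_i=T_{z_i}\oplus D_i$, and put
$\Lambda^0_i:=\PP(K\ev(z_i)\oplus D_i)$, a subspace of dimension $c-e_i$.
By Lemma \ref{lem:differential}, $\pi_q$ is transversal to
$\prod_i\Lambda_i^0$ at $(X,[Z])$. Hence the fiber
$\pi_q^{-1}(\prod_i\Lambda^0_i)$ of $\cJ\to B$ has dimension $sc-\sum_ie_i$
at this point. By the theorem on fiber dimensions, $\cJ\to B$ is dominant.
\end{proof}

\section{Non-uniqueness in the case $n\geq 2$}

Here we suppose that $n\geq2$, and keep the notation of \S 4.
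Each $J\in[r]^{(n-1)}$ determines a line $\ell_J\subset\PP^n$, consisting of
the multiples of the polynomial $z_J$. It carries the $d+1$ vertices
$z_J\cdot(t-a_i)$ $(i\notin J)$. We shall move these vertices along
$\ell_J$.

Let $\phi$ be a linear form on the polynomials in $u$ of degree at most
$d+1$. For $w=(w_0,\ldots,w_d)\in K^{d+1}$, put
$Q_{w,k}:=\prod_{l\neq k}(u-w_l)$ and
$$
\Psi_\phi(w):=
\Big(\big[\phi((u-b_1)Q_{w,k}):\phi((u-b_0)Q_{w,k})\big]\Big)_{0\leq k\leq d}
\in(\PP^1)^{d+1}.
$$
We regard $\Psi_\phi$ as a morphism on the open set where the $w_k$ are
distinct and none of the pairs is $(0,0)$. For $J\in[r]^{(n-1)}$, define
$$
\phi_J(f):=\sum_{i\in[r]\setminus J}\lambda_{J\cup\{i\}}f(a_i).
$$

\begin{lemma}
\label{lem:degree}
Fix $b_0,\ldots,b_n$, and let $a_1,\ldots,a_r$ be general. Then, for every
$J\in[r]^{(n-1)}$, some fiber of $\Psi_{\phi_J}$ contains $d$ points at
which $\Psi_{\phi_J}$ is \'etale.
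\end{lemma}

\begin{proof}
For $\theta\in K^{n+1}$, put $\phi^\theta(f):=\sum_j\theta_jf(b_j)$.
Let $O$ be the set of $\theta$ for which $\Psi_{\phi^\theta}$ has the stated
property. Applying Lemma \ref{lem:etale} to
$(\theta,w)\mapsto(\theta,\Psi_{\phi^\theta}(w))$ and projecting to the
first factor, we see that $O$ is open.

Suppose that $\theta=(\theta_0,\theta_1,0,\ldots,0)$ with
$\theta_0\theta_1\neq0$. In the coordinates $v_l:=(b_0-w_l)/(b_1-w_l)$, the
$k$th component of $\Psi_{\phi^\theta}$ is
$$
-\frac{\theta_0}{\theta_1}\prod_{l\neq k}v_l.
$$
The exponent matrix has size $d+1$, with $0$ on the diagonal and $1$
elsewhere. Its determinant is $(-1)^dd$. Thus $\Psi_{\phi^\theta}$ is
birationally equivalent to an \'etale isogeny of tori of degree $d$, and
$\theta\in O$.

Now fix $J$, and put $h:=\alpha/z_J$. By \eqref{eqn:weights}, for
$i\notin J$,
$$
\lambda_{J\cup\{i\}}=\kappa\,\frac{z_J(a_i)}{\beta(a_i)h'(a_i)},
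\qquad\text{where}\quad
\kappa:=\prod_{k\notin J}\frac{\beta(a_k)}{z_J(a_k)}\neq0.
$$
If $\deg f\leq d+1$, then $\deg(fz_J)\leq\deg(\beta h)-2$, so the residues
of $fz_J/(\beta h)$ at its finite poles add up to zero. This means that
$$
\phi_J=-\kappa\,\phi^{\theta(a)},\qquad\text{where}\quad
\theta_j(a):=\frac{z_J(b_j)}{\beta'(b_j)h(b_j)}.
$$
The map $a\mapsto\theta(a)$ is regular on the open subset of $K^r$ where
$a_i\neq b_j$ for all $i\notin J$ and all $j$. At a point of this subset
with $\{a_i\mid i\in J\}=\{b_2,\ldots,b_n\}$, its value has the form
considered in the preceding paragraph. Hence $\theta(a)\in O$ for general
$a$. Since there are finitely many $J$, the lemma follows.
\end{proof}

\begin{theorem}
\label{thm:lines}
If $n\geq2$, then
$$
\nu(n,d)\geq d^{\,\tau},\qquad\text{where}\quad
\tau:=\left\lceil\frac{1}{n+d}\binom{n+d}{n-1}\right\rceil.
$$
\end{theorem}

\begin{proof}
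Following Graham and Sloane \cite{GS}, sort the $J\in[r]^{(n-1)}$ by the sum
of their elements modulo $r$. Some class contains a family $\cF$ of $\tau$
sets. Distinct $(n-1)$-subsets of one $I\in[r]^{(n)}$ have distinct sums
modulo $r$, so each $I$ contains at most one member of $\cF$.

Choose the $a_i$ as in Lemma \ref{lem:degree}. For
$w=(w^J)_{J\in\cF}\in(K^{d+1})^\cF$, form $Z(w)$ from $Z_0$ by replacing,
for each $J\in\cF$, the $d+1$ vertices on $\ell_J$ with
$$
z_J\cdot(t-w^J_k)\qquad(k=0,\ldots,d).
$$
Let $\Psi:=\prod_{J\in\cF}\Psi_{\phi_J}$, and let $U$ be the set of $w$ for
which $\Psi(w)$ is defined and $\rho_{Z(w)}$ is surjective. Each of these two
conditions is open and holds somewhere, by Lemma \ref{lem:degree} and
Corollary \ref{cor:Z0} respectively. So $U$ is open and dense. By Lemmas
\ref{lem:etale} and \ref{lem:degree}, there is a set $\Omega\subset U$ of
$d^{\,\tau}$ points on which $\Psi$ is constant.

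We compute $R(Z(w))$ for $w\in U$. A form of degree $d$ vanishing on $Z(w)$
vanishes on each $\ell_J$ $(J\in\cF)$, hence on $Z_0$, and is therefore
zero. Thus
\begin{equation}
\label{eqn:quotient}
K^s/R(Z(w))\simeq E,\qquad\dim R(Z(w))=n+1.
\end{equation}
For $x\in S_1$ and $F\in S_d$, put $x_J(u):=x(z_J\cdot(t-u))$ and
$F_J(u):=F(z_J\cdot(t-u))$. These are polynomials in $u$ of degree at most
$1$ and at most $d$. In \eqref{eqn:identity} with $G=xF$, the vertices on
$\ell_J$ contribute $\phi_J(x_JF_J)$. Expanding $F_J$ by Lagrange's formula
at the nodes $w^J_k$, we obtain
\begin{align*}
\sum_j\mu_jx(y_j)F(y_j)
={}&\sum_{I}\lambda_Ix(z_I)F(z_I)\\
&+\sum_{J\in\cF}\sum_{k=0}^d
\frac{\phi_J(x_JQ_{w^J,k})}{Q_{w^J,k}(w^J_k)}\,F(z_J\cdot(t-w_k^J)),
\end{align*}
where $I$ runs over the sets containing no member of $\cF$. For each $x$,
this is an element of $R(Z(w))$. The resulting map $S_1\to R(Z(w))$ is
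injective, because the $y_j$ form a basis of $V$. By \eqref{eqn:quotient},
it is bijective.

Fix $w\in\Omega$, and let $w'\in\Omega$. Since $\Psi(w)=\Psi(w')$, for each
$J$ and $k$ the linear forms $x\mapsto\phi_J(x_JQ_{w^J,k})$ and
$x\mapsto\phi_J(x_JQ_{w'^J,k})$ differ by a nonzero factor. Hence an
invertible diagonal matrix carries $R(Z(w'))$ onto $R(Z(w))$. By
\eqref{eqn:quotient}, it induces $\gamma_{w'}\in\Gamma$ with
$\gamma_{w'}[Z(w')]=[Z(w)]$. By Lemma \ref{lem:differential} and
equivariance, $\pi_s$ is \'etale at $(\gamma_{w'}X,[Z(w)])$.

By Lemma \ref{lem:etale}, it remains to show that the varieties
$\gamma_{w'}X$ $(w'\in\Omega)$ are distinct. If
$\gamma_{w'}X=\gamma_{w''}X$, then $\gamma_{w''}^{-1}\gamma_{w'}$ induces an
automorphism $\sigma$ of $\PP^n$ taking the points of $Z(w')$, in order, to
those of $Z(w'')$. It preserves each $\ell_J$ $(J\in\cF)$. It fixes all the
$[y_j]$, so it preserves each hyperplane $p_{b_j}=0$. These hyperplanes meet
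$\ell_J$ in the $n+1\geq3$ distinct points $[z_J\cdot(t-b_j)]$. Hence
$\sigma$ is the identity on $\ell_J$, and $w'=w''$.
\end{proof}

Combined with the classical theorem on rational normal curves, this gives
the following.

\begin{corollary}
The Veronese variety through $s$ general points is unique if and only if
$n=1$.
\end{corollary}

\section{Generalization of Shang's bound \cite{Shang}}

In this section $K$ has characteristic zero and $n\geq3$. Under a
divisibility condition, we obtain a second bound by counting roots of a line
bundle on an auxiliary curve. For $d=2$ this idea is due to Coble
\cite{Coble} and Shang \cite{Shang}. The new ingredient is Theorem
\ref{thm:criterion}, which shows that the solutions so obtained are
isolated.

We use the following case of the maximal rank theorem.

\begin{theorem}[Ballico--Ellia \cite{BE3}, \cite{BE4}, \cite{BEn}]
\label{thm:BE}
For $n\geq3$ and $g\geq0$, there is a smooth connected nondegenerate curve
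$C\subset\PP^n$ of genus $g$ and degree $g+n$ with $H^1(\cO_C(1))=0$, such
that every restriction map $S_m\to H^0(\cO_C(m))$ is injective or
surjective.
\end{theorem}

\begin{theorem}
\label{thm:curves}
Assume that $n\geq3$ and that $g:=(N-1-nd)/(d-1)$ is an integer. Then
$$
\nu(n,d)\geq d^{\,2g}.
$$
\end{theorem}

\begin{proof}
Since $N\geq nd+1$, we have $g\geq0$. Moreover
\begin{equation}
\label{eqn:degrees}
d(g+n)+1-g=N,\qquad(d+1)(g+n)-(2g-2)=s.
\end{equation}
Take $C$ as in Theorem \ref{thm:BE}, with canonical bundle $\omega$.
A general $M\in\Pic^{g+n}(C)$ has the following properties:
\begin{enumerate}
\item[{\rm (a)}]
$M$ is very ample, $H^1(M)=0$, and $\Sym^dH^0(M)\to H^0(M^d)$ is an
isomorphism.
\item[{\rm (b)}]
$M^{d+1}\simeq\omega(D)$ for some sum $D$ of $s$ distinct points of $C$.
\end{enumerate}
Indeed, (a) is an open condition, and $\cO_C(1)$ satisfies it by
\eqref{eqn:degrees} and the Riemann--Roch theorem. For (b), the map
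$M\mapsto M^{d+1}\otimes\omega^{-1}$ is onto $\Pic^s(C)$, and a general line
bundle of degree $s\geq g$ comes from a reduced effective divisor.

Choose $L$ so that $L\otimes\eta$ satisfies (a) and (b) for each of the
$d^{\,2g}$ line bundles $\eta$ with $\eta^d\simeq\cO_C$. Embed $C$ in
$\PP^{N-1}$ by the complete linear system of $L^d$. By (a), this embedding
factors through the embedding in $\PP^n$ given by $M=L\otimes\eta$, followed
by a Veronese embedding. Let $X_\eta\supset C$ be the image of the latter.
The ample generator of $\Pic(X_\eta)$ restricts to $L\otimes\eta$ on $C$, so
the $X_\eta$ are distinct.

Fix $\eta$, and regard the divisor $D$ of (b) as a set of $s$ points of
$\PP^n$. We have
$$
H^0(M^d(-D))=H^0(\omega\otimes M^{-1})=H^1(M)^*=0.
$$
With (a), this gives condition (1) of Theorem \ref{thm:criterion}.
An element of $S_{d+1}$ restricts to a section of $\omega(D)$. Its residue
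at a point of $D$ is a fixed nonzero multiple of its value there, so the
residue theorem gives condition (2).

Hence the set of $\xi\in C^s$ for which $\pi_s$ is \'etale at $(X_\eta,\xi)$
is open and nonempty. As $C^s$ is irreducible, some $\xi$ belongs to this
set for all $\eta$. We conclude by Lemma \ref{lem:etale}.
\end{proof}

\begin{corollary}
For every $n\geq3$, we have $\nu(n,2)\geq2^{n(n-1)}$.
\end{corollary}

\begin{proof}
For $d=2$, we have $g=\binom{n}{2}$.
\end{proof}

\begin{remark}
We have $n!\,N=(d+1)\cdots(d+n)\equiv(n+1)!$ modulo $d-1$. So $g$ is an
integer whenever $d-1$ is prime to $n!$. There are other cases as well.
For $n=d=3$ we get $g=5$, so at least $3^{10}$ Veronese threefolds pass
through $24$ general points of $\PP^{19}$. The exact value of $\nu(n,d)$
remains open in general.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BE3}
E. Ballico and Ph. Ellia,
{\it The maximal rank conjecture for non-special curves in $\PP^3$},
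Invent. Math. {\bf 79} (1985), 541--555.

\bibitem{BE4}
E. Ballico and Ph. Ellia,
{\it On postulation of curves in $\PP^4$},
Math. Z. {\bf 188} (1985), 215--223.

\bibitem{BEn}
E. Ballico and Ph. Ellia,
{\it The maximal rank conjecture for non-special curves in $\PP^n$},
Math. Z. {\bf 196} (1987), 355--367.

\bibitem{CY}
K. C. Chung and T. H. Yao,
{\it On lattices admitting unique Lagrange interpolations},
SIAM J. Numer. Anal. {\bf 14} (1977), 735--743.

\bibitem{Coble}
A. B. Coble,
{\it Associated sets of points},
Trans. Amer. Math. Soc. {\bf 24} (1922), 1--20.

\bibitem{DP}
A. Deopurkar and A. Patel,
{\it Counting 3-uple Veronese surfaces},
preprint, 2024.

\bibitem{DK}
I. Dolgachev and M. Kapranov,
{\it Arrangements of hyperplanes and vector bundles on $\PP^n$},
Duke Math. J. {\bf 71} (1993), 633--664.

\bibitem{EP}
D. Eisenbud and S. Popescu,
{\it The projective geometry of the Gale transform},
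J. Algebra {\bf 230} (2000), 127--173.

\bibitem{GS}
R. L. Graham and N. J. A. Sloane,
{\it Lower bounds for constant weight codes},
IEEE Trans. Inform. Theory {\bf 26} (1980), 37--43.

\bibitem{Harris}
J. Harris,
{\it Algebraic Geometry: A First Course},
Graduate Texts in Mathematics 133, Springer, 1992.

\bibitem{Landesman}
A. Landesman,
{\it Interpolation of varieties of minimal degree},
Int. Math. Res. Not. IMRN (2018); see also arXiv:1605.01117.

\bibitem{LP}
A. Landesman and A. Patel,
{\it Interpolation problems: del Pezzo surfaces},
Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) {\bf 19} (2019); arXiv:1601.05840.

\bibitem{LV}
E. Larson and I. Vogt,
{\it Interpolation for Brill--Noether curves},
Forum Math. Pi {\bf 11} (2023); arXiv:2201.09445.

\bibitem{NOS}
N. Nakashima, G. Okuyama, and M. Saito,
{\it The freeness and minimal free resolutions of modules of differential
operators of a generic hyperplane arrangement},
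J. Algebra {\bf 351} (2012), 294--318; arXiv:1106.1759.

\bibitem{Rado}
R. Rado,
{\it A theorem on independence relations},
Quart. J. Math. Oxford Ser. {\bf 13} (1942), 83--89.

\bibitem{Shang}
R. Shang,
{\it Interpolation for degree 2 Veroneses of odd dimension},
arXiv:2411.16672.

\end{thebibliography}

\end{document}
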